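\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\HH}{\mathbf{H}^2}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}
\title{Surface subgroups of rank one lattices from twisted pants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof that every cocompact lattice in a simple rank one
Lie group of non-compact type contains surface subgroups. The argument
needs no exception for the groups $SO(2m,1)$.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Kahn and Markovic \cite{KM12}, the fundamental group of a
closed hyperbolic three-manifold has a \emph{surface subgroup}, that is, a
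subgroup isomorphic to the fundamental group of a closed surface of genus
at least two. Gromov has asked whether this is true for all one-ended
hyperbolic groups. Hamenst\"adt \cite{H15} gave a positive answer for
cocompact lattices in the simple rank one Lie groups other than
$SO(2m,1)$. Her cases are also covered by the work of Kahn, Labourie and
Mozes \cite{KLM24}, see the survey \cite{Ka22}, and Kahn and Rao
\cite{KR26} settled the case of $SO(2m,1)$ by an additional analysis. The
purpose of this note is to obtain the rank one theorem from a single short
argument.

\begin{theo}\label{main}
Every cocompact lattice in a simple rank one Lie group $G$ of non-compact
type contains surface subgroups.
\end{theo}

Simple Lie groups are understood to have finite center and finitely many
components. We may assume that $G$ is connected and has trivial center,
because a central extension of a surface group by a finite group $Z$ splits
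over the subgroups of index $|Z|$. A cocompact lattice in
$PSL(2,\mathbb R)$ is itself virtually a surface group. For $n\geq 3$ the
group $SO(n,1)$ contains $SO_0(3,1)$, and each of the groups $SU(n,1)$,
$Sp(n,1)$ $(n\geq 2)$ and $F_4^{-20}$ receives a non-trivial homomorphism
from $SU(2,1)$ (see Section IX.3 of \cite{He78}). Thus it is enough to prove
the following statement, in which the rank plays no role.

\begin{theo}\label{general}
Let $G$ be a connected simple Lie group with trivial center which receives a
non-trivial homomorphism from $SO_0(3,1)$ or from $SU(2,1)$. Then every
cocompact lattice $\Gamma<G$ contains surface subgroups.
\end{theo}

The plan of the proof is due to Kahn and Markovic. Mixing produces many
pairs of pants with long cuffs, each made of two tripods and three
connections. These pants are glued to mirror images of such pants with a
shear of length one, and the shear ensures that a short arc crosses few
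cuffs. From Hamenst\"adt we take two further ideas: the pants along a cuff
are distributed almost invariantly under its centralizer, and a real
solution of the gluing equation yields an integral one. As in \cite{KLM24}
we work directly in $\Gamma\backslash G$. We encode surfaces by periodic
pseudo-orbits, a point of view which Bowen \cite{Bo09} used for free groups.

The proof is shorter than the earlier ones for three reasons.

First, incompressibility is reduced to a count of tiles in the hyperbolic
plane and the monotonicity of the function $t\mapsto e^{kt}$. Neither the
ruled surfaces of \cite{H15} nor the limit curves of \cite{KLM24} are
needed. Other approaches to this step can be found in \cite{S12,KW21}.

Second, we twist the cuffs on purpose. To attach two pants, one of them has
to be given a half-turn about the common cuff. In \cite{H15,KLM24} this
half-turn is required to lie in the identity component of the centralizer of
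the cuff, which fails for $SO(2m,1)$. We give every cuff a twist which is
small, but much larger than the errors of the construction. The
one-parameter group through its monodromy then passes close to the
half-turn, and no information about centralizers is required.

Third, the gluing equation is solved by a telescoping sum along this
one-parameter group. This replaces the transport of volume forms in
\cite{H15} and the use of the marriage theorem in \cite{KM12,KLM24,KR26}.

Apart from textbook facts, the only result used without proof is
exponential mixing on $\Gamma\backslash G$.

\section{Setup and tools}\label{setup}

We first outline the argument. We then fix the notation and prove a version
of the Anosov closing lemma.

\subsection{Structure of the proof and outline of the paper}

Let $X=\Gamma\backslash G$. For $G=SO_0(n,1)$ this is the frame bundle of a
hyperbolic orbifold, and the reader may keep this case in mind.

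In Section \ref{tiling} we describe a cocompact Fuchsian group $\Lambda<G$
which depends on a large number $R$. It is built from two rotations $r,s$
and a glide reflection $\theta$. In Section \ref{criterion} we show that a
finite family of points in $X$ which is permuted by $r,s,\theta$ up to small
errors, in a way which respects the relations between these elements, gives
an embedding of a finite index subgroup of $\Lambda$ into $\Gamma$. Pairs of
pants are families of six points which are permuted in this way by $r$ and
$s$. They are constructed in Section \ref{pants}. In Section \ref{gluing} we
find a finite collection of pants on which $\theta$ acts as well.

\subsection{The groups and their flows}

Let $G'$ be the group $SO_0(3,1)$ or $SU(2,1)$ from Theorem \ref{general},
defined by the form $-|x_0|^2+|x_1|^2+\cdots$. The subgroup $H=SO_0(2,1)$
acts on $x_0,x_1,x_2$ and hence on the hyperbolic plane $\HH$. Let
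$A=\{a_t\}<H$ be the subgroup acting on $x_0,x_1$, where $a_t$ has
translation length $|t|$. Define an element $\xi$ of the Lie algebra $\g'$
of $G'$ as follows. For $SO_0(3,1)$ it is $\pi$ times the generator of the
rotations of the $(x_2,x_3)$-plane, and for $SU(2,1)$ it is
$\pi i\,{\rm diag}(1,1,-2)$. In both cases we have the following.
\begin{enumerate}
\item[$\bullet$] $\xi$ commutes with $A$. For $j=\exp\xi$, the group
$\hat H=H\cup Hj$ is the full isometry group of $\HH$, and $j$ is the
reflection in the axis of $A$.
\item[$\bullet$] $\g'=\mathfrak h\oplus V$, where $V$ is an irreducible
$H$-module of dimension $3$ or $5$ whose $A$-fixed vectors are the multiples
of $\xi$.
\end{enumerate}
The homomorphism $G'\to G$ has central kernel, so we may view $\hat H$ as a
subgroup of $G$ and $\g'$ as a subalgebra of the Lie algebra $\g$ of $G$.

Write $\g=\bigoplus_{k\in\mathbb Z}\g_k$, where $a_t$ acts on $\g_k$ by
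$e^{kt}$, and choose a basis adapted to this decomposition. Through the
adjoint representation, the elements of $G$ and of $\g$ become matrices. The
centralizer $L$ of $A$ consists of the block diagonal elements of $G$. We
write $Y^\circ$ for the block diagonal part of a matrix $Y$. If $Y\in\g$,
this is the component of $Y$ in $\g_0$.

Throughout, $R$ is a large integer, and
\[\delta=R^{-2},\qquad a=a_R,\qquad \theta=a_1j\in L.\]
The constants implied by $O(\cdot)$ never depend on $R$, and $R$ is taken to
be large in terms of them. For $g,h\in G$ we write
\[g\approx h\ \text{ if }\ g^{-1}h=1+O(\delta),\qquad
g\simeq h\ \text{ if }\ g\approx h\text{ and }ga\approx ha.\]
Both relations are left invariant. Up to a change of constants, they are
symmetric and transitive, $\approx$ is preserved by right multiplication
with bounded elements of $G$, and $\simeq$ by right multiplication with
bounded elements of $L$. Every entry of $a_{-t}(g^{-1}h-1)a_t$ is a constant
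multiple of some $e^{kt}$ and hence is monotone in $t$. Therefore
\begin{equation}\label{monotone}
g\simeq h\quad\Longrightarrow\quad ga_t\approx ha_t\ \text{ for all }
t\in[0,R].
\end{equation}
We use the same symbols for points of $X$ which have lifts to $G$ related in
this way. As $X$ is compact, two lifts $g\approx h$ of the same point are
equal.

Normalize the Haar measure so that $X$ has volume one. The following is
classical, see \cite{Mo87}, Section 2.4 of \cite{KlM96} and Section 3 of
\cite{KlM99}.

\begin{theorem}\label{mixing}
There are $\kappa>0$ and $m\geq 1$ such that for all smooth functions
$f_1,f_2$ on $X$ and all $t\geq 0$,
\[\int_X f_1(x)f_2(xa_t)\,dx=\int_Xf_1\int_Xf_2
+O\bigl(e^{-\kappa t}\Vert f_1\Vert_{C^m}\Vert f_2\Vert_{C^m}\bigr).\]
\end{theorem}

\subsection{A closing lemma}

We need the closing lemma together with the first order term of the
monodromy.

\begin{lemma}\label{closing}
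Let $p,q,\gamma\in G$ satisfy $q=pa\epsilon_0$ and $\gamma p=qa\epsilon_1$
with $\epsilon_0,\epsilon_1\approx 1$. Then there are $u\simeq p$ and
$v\simeq q$ such that each of $u^{-1}\gamma u$ and $v^{-1}\gamma v$ has the
form $a^2l$ with $l\in L$ and
\[l=1+(\epsilon_0-1)^\circ+(\epsilon_1-1)^\circ+O(\delta^2).\]
\end{lemma}

\begin{proof}
Let $P^\pm<G$ be the two groups of block triangular elements, with Lie
algebras $\bigoplus_{\pm k\geq 0}\g_k$. Then $P^+\cap P^-=L$. (In rank one,
$G/P^\pm$ is the ideal boundary of the symmetric space.) Near the base point
of $G/P^\pm$ use exponential coordinates in $\bigoplus_{\pm k<0}\g_k$. In
these coordinates $a^{\pm1}$ is a linear contraction by a factor of at most
$e^{-R}$, while $\epsilon_i^{\pm1}$ moves points by $O(\delta)$. So there
are closed balls $U^\pm$ of radius $O(\delta)$ about the base points with
$(a\epsilon_i)^{\pm1}U^\pm\subset U^\pm$ for $i=0,1$. This means that
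\[\gamma pU^+\subset qU^+\subset pU^+,\qquad
pU^-\subset qU^-\subset\gamma pU^-.\]
By Brouwer's theorem, $\gamma$ has fixed points
$\zeta^\pm\in pU^\pm\cap qU^\pm$.

The orbit map $G\to G/P^+\times G/P^-$ is a submersion at the identity.
Hence there are $b_0,b_1\approx 1$ such that $u=pb_0$ and $v=qb_1$ map the
base points to $\zeta^\pm$. The same is then true for $\gamma u$, and so
$v=ual_0$ and $\gamma u=val_1$ with $l_0,l_1\in L$. Equivalently,
\begin{equation}\label{conj}
(a^{-1}b_0a)\,l_0=\epsilon_0b_1,\qquad (a^{-1}b_1a)\,l_1=\epsilon_1b_0.
\end{equation}
Conjugation by $a$ does not change diagonal blocks. Thus
$b_0^\circ l_0=(\epsilon_0b_1)^\circ$ and
$b_1^\circ l_1=(\epsilon_1b_0)^\circ$, which gives
\begin{align*}
l_0&=1+(\epsilon_0-1)^\circ+(b_1-b_0)^\circ+O(\delta^2),\\
l_1&=1+(\epsilon_1-1)^\circ+(b_0-b_1)^\circ+O(\delta^2).
\end{align*}
Now (\ref{conj}) shows that $a^{-1}b_ia\approx1$, so that $u\simeq p$ and
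$v\simeq q$. Finally, $u^{-1}\gamma u=a^2l_0l_1$ and
$v^{-1}\gamma v=a^2l_1l_0$.
\end{proof}

\section{A tiling of the hyperbolic plane}\label{tiling}

In this section we describe the model for our surfaces. It is an orbifold
quotient of the perfect surfaces of \cite{KM12}.

Fix a point $o$ on the axis of $A$. On one side of the axis, let
$D\subset\HH$ be the quadrilateral with vertices $o,ao,ao',o'$ which has
right angles at $o,ao$ and angles $\pi/3$ at $o',ao'$. Let $s\in H$ be the
rotation by $\pi$ about the midpoint of $[o',ao']$, and let $r=a^{-1}s$.
Then $r$ is a rotation of order three about $o'$, and
\[a=sr^{-1}.\]
As $R\to\infty$, the quadrilateral converges to a triangle with angles
$\pi/2,\pi/3,0$. In particular $o'$ converges, and $r$ converges to a
rotation $r_\infty$ which cyclically permutes the sides of an ideal
triangle. One of these sides is the axis of $A$.

By Poincar\'e's polygon theorem, $\Delta=\langle r,s\rangle$ is a discrete
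group isomorphic to $\mathbb Z/3*\mathbb Z/2$, and $W=\Delta D$ is a convex
set bounded by the translates of the axis of $A$. The quotient
$\Delta\backslash W$ is a disc with two cone points and with geodesic
boundary of length $R$. Glue it to its mirror image with a shear of length
one. The result is a closed hyperbolic orbifold with fundamental group
\[\Lambda=\Delta*_{\langle a\rangle}\theta\Delta\theta^{-1}<H.\]
The $\Lambda$-translates of $W$ and of $\theta W$ tile $\HH$. We call them
the \emph{black} and the \emph{white chambers}, and we call their boundary
lines \emph{leaves}.

The set $Q=D\cup sD$ is a convex hexagon with two \emph{long sides}
$a_{[0,R]}o$ and $sa_{[0,R]}o$. Its other four sides are called \emph{legs}.
The chambers are subdivided into the \emph{tiles}
\[tQ,\qquad t\in\cT=\Lambda\cup\Lambda\theta .\]
We have $\cT\Delta=\cT$, and the tile $tQ$ has exactly two \emph{labels} $t$
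and $ts$. A point on a long side of a tile can be written as $ta_\tau o$ for
a label $t$ and some $\tau\in[0,R]$. We call $\tau$ its \emph{position} in
this tile. Tiles meet in two ways.
\begin{enumerate}
\item[(a)] Two tiles of the same chamber which meet have the form $tQ$ and
$trQ$, and their intersection is a leg issuing from $to'$.
\item[(b)] For $t\in\Lambda$, the long side $ta_{[0,R]}o$ of the black tile
$tQ$ meets the two white tiles $t\theta Q$ and $t\theta a^{-1}Q$. Since
$\theta a_\tau o=a_{\tau+1}o$, a point with position $\tau$ on the black
side has position $\tau-1$ modulo $R$ on the white side.
\end{enumerate}

The tiles are exponentially thin in the middle. The following estimate,
which goes back to \cite{KM12}, is the reason for the shear.

\begin{lemma}\label{count}
A geodesic segment of length at most $6$ which misses the vertices of the
tiles and is not contained in a leaf meets $O(R)$ tiles.
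\end{lemma}

\begin{proof}
Let $E=[o,o']\cup a_{[-1,1]}o$. As $R\to\infty$, the union of $Q,rQ,r^2Q$
converges to an ideal triangle, and the other tiles of $W$ leave every
compact set. Hence there is a number $c\in(0,1)$, independent of $R$, such
that the $c$-neighborhood of $E$ in $W$ meets only these three tiles and no
leaf other than the axis of $A$. It suffices to consider a segment of length
less than $c$. The leaves cut it into pieces, each of which meets at most
three tiles of its chamber, and we have to count the pieces.

A piece other than the first and the last joins two distinct leaves, so it
misses the translates of $E$ belonging to its chamber. It therefore crosses
a single tile from one long side to the other, and it enters and leaves at
positions $\tau,\tau'\in(1,R-1)$. The signed distance to the common
perpendicular bisector of the two long sides equals $\tau-R/2$ at the entry
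and $R/2-\tau'$ at the exit. Thus $\tau'=R-\tau$, with an error not
exceeding the length of the piece.

Consider three consecutive such pieces, the first of which is black and
enters at position $\tau$. Up to a total error of less than $c$, it leaves
at $R-\tau$, the white piece enters at $R-\tau-1$ and leaves at $\tau+1$,
and the next black piece enters at $\tau+2$. So the entry positions of
successive black pieces increase by more than one, and there are at most $R$
of them.
\end{proof}

\section{Surfaces from pseudo-orbits}\label{criterion}

The goal of this section is a criterion for the existence of a surface
subgroup. Permutations act on the right.

\begin{definition}\label{pseudo}
A \emph{periodic pseudo-orbit} consists of a finite set
$\Omega\neq\emptyset$, three permutations of $\Omega$, again denoted by
$r,s,\theta$, and a map $f:\Omega\to X$. We require that $r^3=s^2=1$, that
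$\theta$ commutes with $a=sr^{-1}$, and that for all $\omega\in\Omega$
\begin{equation}\label{orbit}
f(\omega s)=f(\omega)s,\qquad f(\omega r)\approx f(\omega)r,\qquad
f(\omega\theta)\simeq f(\omega)\theta .
\end{equation}
\end{definition}

Assume for the rest of this section that a periodic pseudo-orbit is given.

\begin{lemma}\label{lift}
There are a torsion-free subgroup $\Lambda_0<\Lambda$ of finite index, a
homomorphism $\rho:\Lambda_0\to\Gamma$ and a map $F:\cT\to G$ such that for
$t\in\cT$ and $\lambda\in\Lambda_0$
\[F(\lambda t)=\rho(\lambda)F(t),\qquad F(ts)=F(t)s,\qquad
F(tr)\approx F(t)r,\]
and such that $F(t\theta)\simeq F(t)\theta$ for $t\in\Lambda$.
\end{lemma}

\begin{proof}
Let $\tilde\Omega=\{(\omega,g)\in\Omega\times G\mid \Gamma g=f(\omega)\}$,
and let $\tilde f(\omega,g)=g$. The permutations $r,s,\theta$ have unique
lifts to $\tilde\Omega$ for which $\tilde f$ satisfies (\ref{orbit}) in $G$.
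These lifts commute with the left action of $\Gamma$.

We claim that the lifts satisfy the same relations. As close lifts of a
point of $X$ are equal, it is enough to check that the two sides of each
relation lead to close values of $\tilde f$. This is clear for $s^2=1$, and
also for $r^3=1$ since $r$ is bounded. Moreover,
$\tilde f(\tilde\omega a)\approx\tilde f(\tilde\omega)a$ for all
$\tilde\omega\in\tilde\Omega$. By the definition of $\simeq$ we obtain
\[\tilde f(\tilde\omega\theta a)\approx\tilde f(\tilde\omega\theta)a
\approx\tilde f(\tilde\omega)\theta a=\tilde f(\tilde\omega)a\theta
\approx\tilde f(\tilde\omega a)\theta\approx\tilde f(\tilde\omega a\theta),\]
which proves the claim.

Thus $\Delta$ acts on $\tilde\Omega$, and so does $\theta\Delta\theta^{-1}$,
by conjugating with the permutation $\theta$. The two actions agree on $a$
and define an action of $\Lambda$. Fix a point
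$\tilde\omega=(\omega,g)$, and let $\Lambda_0$ be a torsion-free subgroup of
finite index in the stabilizer of $\omega\in\Omega$. Define $\rho$ by
$\tilde\omega\lambda=\rho(\lambda)\tilde\omega$. For $t\in\Lambda$ put
$F(t)=\tilde f(\tilde\omega t)$ and
$F(t\theta)=\tilde f((\tilde\omega t)\theta)$. The assertions now follow
from (\ref{orbit}).
\end{proof}

To a tile $T=tQ$ associate the element $g_T=F(t)t^{-1}\in G$. It does not
depend on the choice of the label, and
$g_{\lambda T}=\rho(\lambda)g_T\lambda^{-1}$ for $\lambda\in\Lambda_0$. One
may think of $g_T$ as an isometry which places $T$ in the symmetric space of
$G$. Nearby tiles are placed in almost the same way.

\begin{lemma}\label{charts}
Let $h\in H$, and let $T,T'$ be tiles which meet the closed ball of radius
two about $ho$. Then $(g_Th)^{-1}g_{T'}h=1+O(1/R)$.
\end{lemma}

\begin{proof}
We first show that $g_Th\approx g_{T'}h$ if $T$ and $T'$ have a common point
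at distance $O(1)$ from $ho$. Since $\approx$ is preserved by bounded right
multiplication, it is enough to check this for one element $h\in\hat H$ with
$ho$ at distance $O(1)$ from the common point.

If $T=tQ$ and $T'=trQ$ as in (a), take $h=tr$. The assertion is then
$F(t)r\approx F(tr)$. If $T=tQ$ and $T'=t\theta Q$ as in (b), take
$h=t\theta a_\tau$ with $\tau\in[0,R]$. The assertion is then
$F(t)\theta a_\tau\approx F(t\theta)a_\tau$, which holds by
(\ref{monotone}). If $T=tQ$ and $T'=t\theta a^{-1}Q$, the common point is
within distance one of $t\theta o$. At $t\theta o$ the tile $t\theta Q$
meets both $T$ and $T'$, and we combine the two previous cases.

In the general case, join interior points of $T$ and $T'$ in the ball of
radius three about $ho$ by a segment which misses all vertices. By Lemma
\ref{count}, the element $(g_Th)^{-1}g_{T'}h$ is a product of $O(R)$ factors
of the form $1+O(\delta)$, and $R\delta=1/R$.
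\end{proof}

\begin{proposition}\label{injective}
For sufficiently large $R$ the homomorphism $\rho$ is injective. Hence if a
periodic pseudo-orbit exists, then $\Gamma$ contains surface subgroups.
\end{proposition}

\begin{proof}
Let $1\neq\lambda\in\Lambda_0$. This element is hyperbolic. After passing to
a power, we may assume that $\lambda=ha_{n\tau}h^{-1}$ with $h\in H$,
$n\geq1$ and $\tau\in[1,2]$. For $0\leq k\leq n$ let $h_k=ha_{k\tau}$, and
choose tiles $T_k\ni h_ko$ with $T_n=\lambda T_0$. The elements
$w_k=g_{T_k}h_k$ satisfy $w_n=\rho(\lambda)w_0$. By Lemma \ref{charts} we
have $w_k^{-1}w_{k+1}=\epsilon_ka_\tau$ with $\epsilon_k=1+O(1/R)$, and so
\[w_0^{-1}\rho(\lambda)w_0=(\epsilon_0a_\tau)(\epsilon_1a_\tau)\cdots
(\epsilon_{n-1}a_\tau).\]

Give column vectors the maximum norm, and write them as $v=v_++v_-$
according to the sum of $\bigoplus_{k>0}\g_k$ and $\bigoplus_{k\leq0}\g_k$.
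The matrix $a_\tau$ multiplies $|v_+|$ by at least $e$ and does not increase
$|v_-|$. For large $R$, the matrix $\epsilon_k$ moves each vector by at most
a tenth of its norm. Therefore $\epsilon_ka_\tau$ maps the cone
$\{|v_-|\leq|v_+|\}$ into itself, and on this cone it multiplies $|v_+|$ by
at least two. It follows that $\rho(\lambda)\neq1$.
\end{proof}

\section{Constructing twisted pants}\label{pants}

In this section we construct a measure on pairs of pants, and a flow on
their cuffs which almost preserves the induced measure. The twist is
produced by the following element $\beta$.

\begin{lemma}\label{beta}
There is $\beta\in\g$ with $\beta=O(1)$ and
$(\beta-r\beta r^{-1})^\circ=\xi$.
\end{lemma}

\begin{proof}
The linear map $V\to\mathbb R\xi$, $Y\mapsto Y^\circ$, is non-zero and
$A$-invariant. As $V$ is irreducible, it is not $H$-invariant. The
translations along the three sides of an ideal triangle generate $H$, so the
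map is not invariant under $r_\infty$. Thus there is $Y\in V$ with
$(Y-r_\infty Yr_\infty^{-1})^\circ=\xi$. Since $r\to r_\infty$, a bounded
multiple of $Y$ has the required property.
\end{proof}

Choose a smooth function $\varphi\geq0$ on $G$ with integral one which is
supported on elements
\begin{equation}\label{support}
b=1+\delta\beta+O(\delta^2)
\end{equation}
and whose $C^m$-norm is bounded by a fixed power of $R$. For $x,z\in X$ put
$K(x,z)=\varphi(b)$ if $z=xb$ with $b$ in the support of $\varphi$, and
$K(x,z)=0$ otherwise. Let $\mu$ be the measure on $X^5$ whose density at
$(x,y,z_0,z_1,z_2)$ is
\[\prod_{i\in\mathbb Z/3}K(xr^i,z_i)\,K(yr^{-i},z_is).\]

\begin{definition}
A \emph{pair of pants} is a point of $X^5$ at which this density is
positive. Its three \emph{cuffs} are the points $(z_i,z_{i+1}s)\in X^2$.
\end{definition}

Here $x$ and $y$ are the two tripods, and $z_0,z_1,z_2$ are the initial
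frames of the three connections between them. Every pair of pants satisfies
\begin{equation}\label{corners}
z_{i+1}\approx z_ir,\qquad z_{i-1}s\approx z_isr .
\end{equation}
The measure $\mu$ is invariant under
$(x,y,z_0,z_1,z_2)\mapsto(xr,yr^{-1},z_1,z_2,z_0)$. Hence the three cuffs
push $\mu$ forward to the same measure $\nu$ on $X^2$. We compare $\nu$ with
the measure
\[d\nu_0=k(p,qs)\,k(q,ps)\,dp\,dq,\qquad\text{where}\quad
k(z,z')=\int_XK(x,z)K(xr,z')\,dx .\]
Let $\cC\subset X^2$ be the set on which the density of $\nu_0$ is positive.

\begin{lemma}\label{density}
We have $\mu\neq0$, and $\nu=\psi\nu_0$ for a function $\psi=1+O(\delta^2)$
on $\cC$.
\end{lemma}

\begin{proof}
Recall that $s=ar$ and that $r$ is bounded. Apply Theorem \ref{mixing} to
the functions $z\mapsto K(x,z)$ and $z\mapsto K(y,zr)$. They have integral
one, and their norms are bounded by a power of $R$. Thus, uniformly in $x$
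and $y$,
\[\int_XK(x,z)K(y,zs)\,dz=1+O(\delta^2).\]
In particular $\mu\neq0$. Integrating the density of $\mu$ over $z_2$ in
this way, and then over $x$ and $y$, we get
$(1+O(\delta^2))\,k(z_0,z_1)\,k(z_1s,z_0s)$. Now substitute $p=z_0$ and
$q=z_1s$.
\end{proof}

We say that $(p',q')\in X^2$ is \emph{well attached} to $(p,q)$ if
$p'\simeq p\theta$ and $q'\simeq q\theta$.

\begin{proposition}\label{flow}
There is a flow $\Psi^t$ on $\cC$ which preserves $\nu_0$ and such that
$\Psi^t(p,q)$ is well attached to $(p,q)$ whenever $|t-1|\leq\delta$.
\end{proposition}

\begin{proof}
Let $(p,q)\in\cC$. As $k(q,ps)>0$, we have $q=xb$ and $ps=xrb'$ for some
$x\in X$ and some $b,b'$ as in (\ref{support}). Hence $q=pa\epsilon_0$ with
$\epsilon_0=r(b')^{-1}r^{-1}b$. By symmetry $p=qa\epsilon_1$, and
\begin{equation}\label{errors}
\epsilon_i=1+\delta(\beta-r\beta r^{-1})+O(\delta^2)\qquad(i=0,1).
\end{equation}
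The small elements $\epsilon_i$ are determined by $(p,q)$. The density of
$\nu_0$ equals $\chi(\epsilon_0)\chi(\epsilon_1)$, where
$\chi(\epsilon)=\int_G\varphi(b)\varphi(r^{-1}b\epsilon^{-1}r)\,db$.

We can therefore write $\cC=\Gamma\backslash\tilde\cC$, where $\tilde\cC$ is
the set of all $(p,q,\gamma)\in G\times G\times\Gamma$ such that
\[\epsilon_0=a^{-1}p^{-1}q\quad\text{and}\quad
\epsilon_1=a^{-1}q^{-1}\gamma p\]
satisfy $\chi(\epsilon_0)\chi(\epsilon_1)>0$. The group $\Gamma$ acts by
left multiplication on $p,q$ and by conjugation on $\gamma$. For each fixed
$\gamma$, the lift of $\nu_0$ is $\chi(\epsilon_0)\chi(\epsilon_1)\,dp\,dq$.
This measure is preserved if $p$ and $q$ are multiplied on the left by the
same element of the centralizer of $\gamma$.

Let $(p,q,\gamma)\in\tilde\cC$. By Lemma \ref{closing}, Lemma \ref{beta} and
(\ref{errors}), there is $u\simeq p$ with
\[u^{-1}\gamma u=a^2l,\qquad l\in L,\qquad l=1+2\delta\xi+O(\delta^2).\]
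Define a one-parameter subgroup of the centralizer of $\gamma$ by
\[c_\gamma(t)=u\,a_t\exp\Bigl(\frac{t}{2\delta}\log l\Bigr)u^{-1}.\]
It depends only on $\gamma$. Namely, suppose that also
$(ug)^{-1}\gamma(ug)=a^2l'$ with $l'\in L$ and $l'\approx1$. For both $a^2l$
and $a^2l'$, the space $\g_k$ is the sum of the generalized eigenspaces for
the eigenvalues of modulus between $e^{2Rk}/2$ and $2e^{2Rk}$. So $g$
preserves each $\g_k$ and lies in $L$. Then $l'=g^{-1}lg$ and
$\log l'=g^{-1}(\log l)g$, and we obtain the same subgroup.

In particular $c_{\eta\gamma\eta^{-1}}=\eta c_\gamma\eta^{-1}$ for
$\eta\in\Gamma$. Hence
\[\Psi^t(p,q,\gamma)=(c_\gamma(t)p,\,c_\gamma(t)q,\,\gamma)\]
descends to a flow on $\cC$ which preserves $\nu_0$. We have
$(2\delta)^{-1}\log l=\xi+O(\delta)$ and $\theta=a_1\exp\xi$. So for
$|t-1|\leq\delta$ the element $u^{-1}c_\gamma(t)u\in L$ equals
$\theta+O(\delta)$, and
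\[c_\gamma(t)p\simeq c_\gamma(t)u\simeq u\theta\simeq p\theta .\]
Using the element $v\simeq q$ of Lemma \ref{closing} in place of $u$, we get
$c_\gamma(t)q\simeq q\theta$.
\end{proof}

\section{The gluing equation}\label{gluing}

We first match the cuffs at the level of measures. If $\nu$ were equal to
$\nu_0$, the map $\Psi^1$ would do this. The error is absorbed by letting
about half of the mass flow a little longer.

\begin{lemma}\label{transport}
There is a measure $\hat\nu$ on $\cC\times\cC$, both of whose marginals
equal $\nu$, which is concentrated on pairs whose second member is well
attached to the first.
\end{lemma}

\begin{proof}
Let $N=1/\delta=R^2$ and $S=\Psi^\delta$. With $\psi$ as in Lemma
\ref{density}, put
\[\psi_1=\frac12-\sum_{n=1}^N(\psi\circ S^n-1),\qquad\psi_0=\psi-\psi_1 .\]
Both functions equal $1/2+O(\delta)$ and hence are positive. The sum
telescopes to give $\psi_1\circ S^{-1}-\psi_1=\psi\circ S^N-\psi$, that is,
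$\psi_0+\psi_1\circ S^{-1}=\psi\circ S^N$. Since $S$ preserves $\nu_0$, this
says that
\[S^N_*(\psi_0\nu_0)+S^{N+1}_*(\psi_1\nu_0)=\psi\nu_0=\nu .\]
By Proposition \ref{flow}, the measure
$\hat\nu=({\rm id},S^N)_*(\psi_0\nu_0)+({\rm id},S^{N+1})_*(\psi_1\nu_0)$ is
as required.
\end{proof}

Next we pass to a finite family, in which repetitions are allowed.

\begin{lemma}\label{finite}
There are a non-empty finite family of pants and a permutation $\sigma$ of
the family of their cuffs such that $\sigma(e)$ is well attached to $e$ for
every cuff $e$.
\end{lemma}

\begin{proof}
Since $X$ is compact, it can be partitioned into finitely many Borel sets in
each of which any two points satisfy $x\simeq x'$, with implied constant
one. The \emph{type} of a point of $X^2$ is the pair of sets containing its
coordinates, and the type of a pair of pants is the triple of the types of
its cuffs. Let $w(P)$ be the $\mu$-measure of the pants of type $P$, and let
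$n_c(P)$ be the number of entries of $P$ equal to $c$. Let $w(c,c')$ be
three times the $\hat\nu$-measure of the pairs of types $c,c'$. For every
type $c$ we have the \emph{gluing equation}
\[\sum_Pn_c(P)\,w(P)=\sum_{c'}w(c,c')=\sum_{c'}w(c',c),\]
as all three sums equal three times the $\nu$-measure of the points of type
$c$.

This is a finite homogeneous linear system with integral coefficients.
Discard the unknowns whose value is zero. The remaining system has a
positive real solution, hence a positive rational solution, and hence a
positive integral solution $w'$. Choose $w'(P)$ pants of each remaining type
$P$. By the gluing equation, there is a permutation $\sigma$ of their cuffs
which maps exactly $w'(c,c')$ cuffs of type $c$ to cuffs of type $c'$. If
$w'(c,c')>0$, then some point of type $c'$ is well attached to some point of
type $c$. After enlarging the implied constant, this holds for all points of
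these types.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Index the pants from Lemma \ref{finite} by a finite set $I$, so that their
cuffs are indexed by $I\times\mathbb Z/3$. Let
$\Omega=I\times\mathbb Z/3\times\{0,1\}$. If $z_0,z_1,z_2$ are the frames of
the pair of pants with index $n$, put
\[f(n,i,0)=z_i,\qquad f(n,i,1)=z_is .\]
Let $s$ change the last coordinate, and let
\[(n,i,0)r=(n,i+1,0),\qquad (n,i,1)r=(n,i-1,1).\]
Then $r^3=s^2=1$ and $f(\omega s)=f(\omega)s$, and (\ref{corners}) says that
$f(\omega r)\approx f(\omega)r$.

The permutation $a=sr^{-1}$ exchanges $(n,i,0)$ and $(n,i+1,1)$. So the cuff
with index $e=(n,i)$ is the image under $f$ of the $a$-orbit
$\bigl((e,0),(e,0)a\bigr)$. Let $\theta$ map $(e,0)$ to $(\sigma(e),0)$ and
$(e,0)a$ to $(\sigma(e),0)a$. This permutation commutes with $a$. Since
$\sigma(e)$ is well attached to $e$, we have
$f(\omega\theta)\simeq f(\omega)\theta$ for all $\omega\in\Omega$.

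We have constructed a periodic pseudo-orbit for every large $R$, with
implied constants independent of $R$. Proposition \ref{injective} completes
the proof of Theorem \ref{general}, and with it the proof of Theorem
\ref{main}.
\end{proof}

\section{Concluding remarks}

The twist is used only in Proposition \ref{flow}. For $G=SO(2m,1)$ with
$m\geq2$, a generic monodromy fixes a normal direction of the cuff. Pants
which approach the cuff from this direction cannot be moved to the opposite
side by the identity component of the centralizer. This is the obstruction
described in the last section of \cite{H15}. Kahn and Rao \cite{KR26}
overcome it by showing that, for a suitable family of pants, all normal
directions occur with comparable frequency. Our pants avoid it: the
monodromy is $\exp(2\delta\xi+O(\delta^2))$, so they approach the cuff close
to the plane in which it rotates fastest.

Hamenst\"adt conjectured in \cite{H15} that her theorem extends to higher
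rank. Theorem \ref{general} confirms this in many cases, among them
$SO(p,q)$ for $p\geq3$ and $q\geq1$, $Sp(2n,\mathbb R)$ for $n\geq2$, and
$SL(n,\mathbb R)$ for $n\geq4$. Complex groups and several other families
were treated in \cite{KLM24}, with control on the limit curves. For
$PSL(n,\mathbb R)$ with $n\geq4$, Luo and Yu \cite{LY26} recently found
surface subgroups of genus two by a different method. Our argument does not
apply to $SL(3,\mathbb R)$, and it says nothing about lattices which are not
cocompact.

\end{document}
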